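\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amssymb,amsmath}
\newenvironment{proof}{\par\noindent\emph{Proof.}\ }{\hfill$\Box$\par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sz}{\operatorname{Sz}}
\newcommand{\M}{\mathcal M}
\begin{document}
\title{Remarks on Deformations of Dessins d'Enfants and\\
Belyi Functions with Alternating Monodromy\\ and Bounded Bad Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We deform a regular dessin d'enfant of given divisor type by a single nonapparent point.
The parameter curves of these deformations carry Belyi functions over $\mathbb Q$ of
arbitrarily large degree, with alternating monodromy and with good reduction outside a
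fixed set of primes. This proves a conjecture of D.~P.~Roberts, and does so in every
hyperbolic divisor type. The construction also gives alternating characteristic quotients
of all cocompact Fuchsian groups, and infinitely many alternating quotients of each braid
group on at least three strands.
\vspace{12pt}\\
{\bf Short title}: Full Belyi Functions with Bounded Bad Reduction
\end{abstract}

\section{Introduction}
 \label{sec:intro}
In~\cite{K} A.~V.~Kitaev studied one-parameter deformations of dessins d'enfants in order
to construct algebraic solutions of the sixth Painlev\'e equation. His coverings have
three fixed critical values and a moving one, over which just one point is ramified. The
points over each fixed value are sorted into {\it apparent} ones, whose multiplicities have
a common divisor and which can be forgotten after the pull-back, and {\it nonapparent} ones.
The three divisors form the {\it divisor type} ($D$-type), and the Riemann--Hurwitz formula
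turns it into an inequality which governs the classification. Here we use this terminology,
and the sorting by $D$-type, for an arithmetic question that is not considered in~\cite{K}.

By the work of A.~Grothendieck~\cite{SGA1} and S.~Beckmann~\cite{Be}, a Belyi function has
good reduction at the primes that do not divide the order of its monodromy group. Call a
function of degree $n$ {\it full} if this group is $A_n$ or $S_n$. For full functions the
criterion says nothing about the primes up to $n$, and the familiar examples do acquire
more and more bad primes. For instance, $x^a(1-x)^b$ with coprime $a,b$ is bad at all
divisors of $ab(a+b)$.

D.~P.~Roberts and A.~Venkatesh~\cite{RV} found a source of exceptions in higher dimensions.
They call a finite set of primes $P$ {\it anabelian} if it contains all primes dividing the
order of some nonabelian finite simple group; examples are $\{2,3,5\}$ and $\{2,3,7\}$.
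They proved that suitable Hurwitz spaces are full coverings of configuration spaces, of
unbounded degree, with bad reduction inside $P$. The dimension of the base grows with the
degree. Roberts~\cite{Ro} restricted such coverings to lines with three cusps, computed many
examples, and conjectured the following:
\begin{quote}
{\it For every anabelian $P$ there are full Belyi functions of arbitrarily large degree,
defined over $\mathbb Q$, with good reduction outside $P$.}
\end{quote}
The difficulty is that such a line contributes only two elements of a large braid group,
so there is no evident reason for fullness to survive the restriction. To my knowledge the
conjecture has remained open. We prove it below, with the $D$-type prescribed in advance.

If the primes are ignored, much is known. M.~Conder~\cite{Co} proved that almost all
alternating groups are quotients of the $(2,3,7)$ triangle group, and B.~Everitt~\cite{Ev}
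extended this to all non-elementary finitely generated Fuchsian groups. These results
control neither the field of definition nor the reduction. Another line of work concerns
quotients with characteristic kernel. L.~Funar and P.~Lochak~\cite{FL} found simple
characteristic quotients of Lie type for closed surface groups. W.~Chen, A.~Lubotzky and
P.~H.~Tiep~\cite{CLT} did so for the free group of rank two, and L.~Hanany~\cite{Ha}
obtained alternating ones for that group. I do not know of earlier alternating examples
for every closed hyperbolic surface.

Our construction starts from a regular dessin $Y\to\mathbb P^1$ all of whose points are
apparent. We deform it by a covering $Z\to Y$ with a simple Galois group, branched at just
{\it one} of the preimages of a moving point $t$. Since the points over $0,1,\infty$ are
apparent, the parameter curve covers the $t$-line with ramification dividing the $D$-type
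of $Y$. Since there is only one nonapparent point, the loops of $t$ which lift to $Y$ act
by pushing this point around $Y$. They therefore form a {\it normal} subgroup of the
mapping class group of the pointed surface, and fullness passes to normal subgroups.

Several ingredients are borrowed. Coverings branched at one moving point are the device of
Kodaira and Parshin. The normality of the point-pushing subgroup was used to obtain large
monodromy in~\cite{FL} and by B.~Lawrence and A.~Venkatesh~\cite{LV}. Alternating actions
on sets of epimorphisms onto a simple group go back to R.~Gilman~\cite{Gi}. For closed
surfaces of large genus they are due to N.~Dunfield and W.~Thurston~\cite{DT}, whose
argument we adapt to one branch point. What is new is the use of these tools on a tower
over a fixed dessin, which lets the genus grow while the base curve and the primes stay fixed.

In Section~\ref{sec:main} we define the $D$-type of a Belyi function and determine, for
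each anabelian $P$, the $D$-types which contain an infinite series of full functions with
good reduction outside $P$. In Section~\ref{sec:point} we construct the required coverings
over the moduli space of pointed curves of any fixed genus $h\geq2$. In
Section~\ref{sec:belyi} we pull them back to the $t$-line, discuss the $D$-types
$\langle4,4,4\rangle$ and $\langle2,3,7\rangle$, and derive the group-theoretic consequences.

The proof uses the classification of finite simple groups. The degrees it produces are
very large and form a sparse sequence. The conjecture of~\cite{RV} on full {\it number
fields} unramified outside $P$ is a different statement and is not proved here.

\section{$D$-Type of Belyi Functions}
 \label{sec:main}
A {\it Belyi function} of degree $n$ is a morphism of degree $n$ from a smooth projective
geometrically connected curve to $\mathbb P^1$, unramified outside $0,1,\infty$. By its
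monodromy group we always mean the geometric one.

In~\cite{K} the multiplicities over $0,1,\infty$ are written in three boxes. For a Galois
covering each box consists of equal numbers, so all points may be declared apparent. We
define the {\it $D$-type} $\langle m_0,m_1,m_\infty\rangle$ of a Belyi function as that of
its Galois closure. Thus $m_k$ is the order of the local monodromy at $k$, and the monodromy
group is a quotient of the triangle group
$$
\Gamma=\langle x_0,x_1,x_\infty\mid
x_0^{m_0}=x_1^{m_1}=x_\infty^{m_\infty}=x_0x_1x_\infty=1\rangle.
$$
For a Galois covering of degree $d$ and genus $h$ the Riemann--Hurwitz formula reads
\begin{equation}
 \label{eq:RH}
2h-2=d\left(1-\frac1{m_0}-\frac1{m_1}-\frac1{m_\infty}\right).
\end{equation}
The $D$-type is {\it hyperbolic} if the bracket is positive.

For a finite set of primes $P$ put
$$
R=\mathbb Z[1/p:\,p\in P],\qquad U=\mathbb P^1_R\setminus\{0,1,\infty\}.
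$$
A Belyi function over $\mathbb Q$ has {\it good reduction outside $P$} if its restriction
over $U_{\mathbb Q}$ extends to a finite \'etale covering of $U$.
\begin{remark}
 \label{rem:abh}{\rm
This implies good reduction in the usual sense. By Abhyankar's lemma
\cite[XIII, \S5]{SGA1}, a finite \'etale covering of $U$ is, \'etale locally along each
of the three sections, a union of Kummer coverings of degrees prime to the residue
characteristic. Hence the normalization of $\mathbb P^1_R$ in it is smooth over $R$, all
its reductions are tamely ramified with the same multiplicities, and these multiplicities
are products of primes from $P$.}
\end{remark}
\begin{theorem}
 \label{thm:main}
Let $P$ be anabelian. Full Belyi functions of $D$-type $\langle m_0,m_1,m_\infty\rangle$,
defined over $\mathbb Q$ and with good reduction outside $P$, exist in arbitrarily large
degree if and only if the $D$-type is hyperbolic and all prime divisors of
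$m_0m_1m_\infty$ belong to $P$. In that case they can be chosen with alternating
monodromy groups.
\end{theorem}
\begin{proof}
If the $D$-type is not hyperbolic, then $\Gamma$ is solvable or isomorphic to $A_5$, so
full functions have degree at most $5$. The condition on the primes is necessary by
Remark~\ref{rem:abh}. Sufficiency is Proposition~\ref{prop:belyi} below.
\end{proof}
\begin{remark}{\rm
Every anabelian set contains $2$. Thus the $D$-type $\langle4,4,4\rangle$ is available for
every such set, and Theorem~\ref{thm:main} contains the conjecture of Roberts.}
\end{remark}

\section{Deformations with One Nonapparent Point}
 \label{sec:point}
From now on $P$ is anabelian. Let $(Y,y)$ be a closed oriented surface of genus $h\geq2$
with a marked point, and let $\pi=\pi_1(Y,y)$. We use the following facts from~\cite{FM}.
\begin{enumerate}
\item The group $\Mod(Y,y)$ is the fundamental group of the complex moduli stack
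$\M_{h,1}$. Its action on $\pi$ identifies it with the subgroup $\Aut^+(\pi)$ of index
two in $\Aut(\pi)$. It is perfect for $h\geq3$.
\item The inner automorphisms form the normal subgroup $\pi\subset\Mod(Y,y)$ of
point-pushing maps.
\item The push along a simple loop is $T_aT_{a'}^{-1}$, where $T_a$ and $T_{a'}$ are the
Dehn twists about the boundary curves of an annular neighborhood of the loop.
\end{enumerate}

First we choose the group of the covering and its local monodromy. The next statement is
what will make everything defined over $\mathbb Q$.
\begin{proposition}
 \label{prop:T}
There are a nonabelian finite simple group $T$, whose order is a product of primes from
$P$, and an element $z$ of its universal central extension $\widetilde T$, such that $z$ is
conjugate to every generator of $\langle z\rangle$ and the image of $z$ in $T$ has prime
order $\ell$.
\end{proposition}
\begin{proof}
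Passing to a subquotient, we may assume that all proper subgroups of $T$ are solvable. By
Thompson's theorem~\cite{Th}, $T$ is then $\PSL_3(3)$ or one of $\PSL_2(2^p)$,
$\PSL_2(3^p)$, $\PSL_2(p)$, $\Sz(2^p)$, where $p$ is a prime, odd in the second and fourth
cases. Recall that $\PSL_2(4)\cong\PSL_2(5)$. The list of Schur multipliers~\cite{At}
leaves three possibilities.

If $\widetilde T=T$, let $z$ be an involution. If $\widetilde T={\rm SL}_2(q)$ with $q$
odd, let $z$ have order $4$; all such elements are conjugate. Finally, if $T=\Sz(8)$, the
multiplier has order $4$. A subgroup of order $5$ in $\Sz(8)$ is normalized by a Frobenius
group of order $20$, so its generators are conjugate. Let $z$ be the unique lift of order
$5$ of one of them.
\end{proof}

Fix $T$, $z$ and $\ell$. The order of $\widetilde T$ is again a product of primes from $P$.
For a pointed curve $(Y,y)$ over an algebraically closed field of characteristic not in
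$P$, denote by $X(Y,y)$ the set of kernels of the compositions
$$
\pi_1(Y\setminus y)\xrightarrow{\ \rho\ }\widetilde T\longrightarrow T,
$$
where $\rho$ is onto and maps the inertia groups at $y$ onto conjugates of
$\langle z\rangle$. The elements of $X(Y,y)$ are certain Galois coverings $Z\to Y$ with
group $T$, branched only at $y$.

Consider a smooth projective family of curves with a section, and a finite group $G$ whose
order is invertible on the base. By Grothendieck's specialization theorem
\cite[XIII, 2.9]{SGA1}, the isomorphism classes of $G$-coverings of the punctured geometric
fibres form a finite locally constant sheaf on the base, compatible with base change. The
conjugacy class of the inertia groups along the section is locally constant, by Abhyankar's
lemma. Apply this to $\widetilde T$ and $T$, and divide by $\Aut(T)$. We find that the sets
$X(Y,y)$ are the fibres of a finite \'etale covering
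\begin{equation}
 \label{eq:X}
\mathcal X_h\longrightarrow\M_{h,1}\qquad\text{over }R.
\end{equation}
Over $\mathbb C$ its monodromy is the natural action of $\Mod(Y,y)$ on $X(Y,y)$.
Orientation-reversing homeomorphisms act on this set too. By the choice of $z$, each
element of $X(Y,y)$ is represented by some $\rho$ which maps a fixed loop $\partial$ around
$y$ exactly to $z$.

Let $\Sigma_h$ be a compact oriented surface of genus $h$ with one boundary circle
$\partial$, carrying the base point. Let $\Mod(\Sigma_h)$ be its mapping class group
relative to the boundary. The following proposition is a version with boundary of results
of C.~Livingston~\cite{Li} and Dunfield and Thurston~\cite{DT}; see also~\cite{CLP}. We
reproduce their argument in the form we need.
\begin{proposition}
 \label{prop:stable}
Let $G$ be a finite group with $H_1(G,\mathbb Z)=H_2(G,\mathbb Z)=0$, and let $w\in G$. For
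all large $h$, the epimorphisms $\pi_1(\Sigma_h)\to G$ with $\partial\mapsto w$ form exactly
one orbit of $\Mod(\Sigma_h)$.
\end{proposition}
\begin{proof}
Denote the finite set of orbits by $O_h$. We describe a homomorphism by its pairs of values
on the standard generators of the handles. A handle $(g,1)$ is thought of as a tube whose
meridian has trivial monodromy. Sliding a foot of the tube along a loop with monodromy $u$
replaces $g$ by $gu$.

Since $G$ is perfect, $w$ is a product of commutators. Adding handles $(g,1)$ we can make
the homomorphism surjective, so $O_h$ is nonempty for large $h$. Adding a handle $(1,1)$
defines a map $s:O_h\to O_{h+1}$.

We claim that $s$ is onto for $h\geq2|G|$. A surface of genus at least $|G|$ contains a disc
with $|G|$ holes whose boundaries are homologically independent. Let $a_1,\dots,a_{|G|}$ be
standard generators of its fundamental group. Two of the products $a_1\cdots a_i$,
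$0\leq i\leq|G|$, have the same image in $G$. Hence some nonseparating simple closed curve
$a_{i+1}\cdots a_{i'}$ has trivial monodromy. Split off a handle containing this curve and
repeat. From $\Sigma_{h+1}$ we split off in this way $|G|+1$ handles of the form $(g_i,1)$.
Two of the $g_i$ coincide, and sliding one of these tubes over the other gives a handle
$(1,1)$. This proves the claim. Thus $|O_h|$ eventually does not increase, and so $s$ is
bijective for all large $h$.

Now take two epimorphisms $\rho,\rho'$ with boundary value $w$. Represent them by maps
$\Sigma_h\to BG$ which agree on $\partial$, and glue these to a map of a closed oriented
surface. The oriented bordism group $\Omega_2(BG)=H_2(G,\mathbb Z)$ vanishes, so the map
extends to a compact connected oriented $3$-manifold. View this manifold as a cobordism,
relative to $\partial$, between the two copies of $\Sigma_h$, and decompose it into
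$1$-handles and $2$-handles. The middle level is obtained from either end by attaching the
same number $j$ of tubes whose meridians have trivial monodromy. As $\rho$ and $\rho'$ are
onto, we can slide the feet so that all these tubes become handles $(1,1)$. Therefore
$s^j\rho=s^j\rho'$. For large $h$ it follows that $\rho$ and $\rho'$ lie in one orbit.
\end{proof}
\begin{proposition}
 \label{prop:large}
The number $n=|X(Y,y)|$ tends to infinity with $h$, and for all large $h$ the following
hold.
\begin{enumerate}
\item[{\rm(a)}] If $\alpha\in\pi$ is a nonseparating simple loop and $\ell\nmid k$, then
$\alpha^k$ acts nontrivially on $X(Y,y)$.
\item[{\rm(b)}] The images of $\Mod(Y,y)$ and of $\pi$ in the symmetric group of $X(Y,y)$
are both equal to $A_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $h_1$ and an epimorphism $\pi_1(\Sigma_{h_1})\to\widetilde T$ with $\partial\mapsto z$.
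Adding arbitrary handles $(g,1)$ gives $n\geq|T|^{h-h_1}/|\Aut(T)|$.

(a) Let $a,a'$ bound an annular neighborhood of $\alpha$, and let $Y'$ be the complement of
this annulus. Take the base point in $Y'$. Capping $a$ by a disc turns $Y'$ into
$\Sigma_{h-1}$. The quotient of $\pi_1(Y\setminus y)$ by the normal closure of $a$ is
$\pi_1(\Sigma_{h-1})*\mathbb Z$, and in it the loop around $y$ is conjugate to $a'^{\pm1}$.
For $h>h_1$ we thus obtain an element of $X(Y,y)$, represented by
$\bar\rho:\pi_1(Y\setminus y)\to T$, such that
$$
\bar\rho(a)=1,\qquad \bar\rho(a')\text{ has order }\ell,\qquad\bar\rho(\pi_1(Y'))=T.
$$
Let $\bar\rho'$ be its transform by $T_a^kT_{a'}^{-k}$. The two homomorphisms agree on
$\pi_1(Y')$. If they had the same kernel, they would differ by an automorphism of $T$, and
this automorphism would be the identity. But their values on a loop crossing the annulus
once differ by a conjugate of $\bar\rho(a')^{\pm k}\neq1$. So the kernels are different.

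(b) Take six distinct elements of $X(Y,y)$ and represent them by
$\rho_1,\dots,\rho_6:\pi_1(\Sigma_h)\to\widetilde T$ with $\rho_i(\partial)=z$. Distinct
normal subgroups with nonabelian simple quotients are independent (P.~Hall's lemma), so the
induced map to $T^6$ is onto. The image $H$ of $(\rho_1,\dots,\rho_6)$ therefore generates
$\widetilde T^6$ together with the center. Since $\widetilde T^6$ is perfect,
$H\supset[H,H]=\widetilde T^6$.

The first two homology groups of $\widetilde T$ vanish, hence so do those of
$\widetilde T^6$. Proposition~\ref{prop:stable}, with $G=\widetilde T^6$ and
$w=(z,\dots,z)$, shows that $\Mod(Y,y)$ acts $6$-transitively on $X(Y,y)$ for large $h$. By
the classification of finite simple groups, a $6$-transitive group of degree $n$ contains
$A_n$~\cite{Ca}. As $\Mod(Y,y)$ is perfect, its image equals $A_n$. The image of $\pi$ is
normal in it and nontrivial by (a), so it equals $A_n$ as well.
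\end{proof}

So far the genus had to grow. We now return to a fixed genus.
\begin{theorem}
 \label{thm:universal}
Let $P$ be anabelian and $h\geq2$. There are finite \'etale coverings
$\mathcal H_j\to\M_{h,1}$ over $R$, of degrees $n_j\to\infty$, whose fibres $X_j$ over a
complex point $(Y,y)$ have the following properties.
\begin{enumerate}
\item[{\rm(i)}] The monodromy action of $\Aut^+(\pi)$ on $X_j$ extends to $\Aut(\pi)$. For
all large $j$, the images of $\Aut^+(\pi)$ and of $\pi$ both equal $A_{n_j}$.
\item[{\rm(ii)}] Each nontrivial element of $\Aut^+(\pi)$ acts nontrivially on $X_j$ for all
large $j$.
\end{enumerate}
\end{theorem}
\begin{proof}
Given a family of pointed curves over an $R$-scheme, embed it into its Jacobian by means of
the marked point. Pull back the multiplication by $\ell$, which is \'etale since
$\ell\in P$, and mark the origin. The result is again a family of smooth connected pointed
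curves. Repeating this $j$ times, we get a morphism
$$
\M_{h,1}\longrightarrow\M_{h_j,1},\qquad(Y,y)\mapsto(Y_j,y_j),
$$
over $R$, with $h_j\to\infty$. Let $\mathcal H_j$ be the pull-back of the
covering~(\ref{eq:X}) in genus $h_j$, so that $X_j=X(Y_j,y_j)$.

Over $\mathbb C$ the groups $\pi_{(j)}=\pi_1(Y_j,y_j)$ are the characteristic subgroups
$$
\pi_{(0)}=\pi,\qquad\pi_{(j+1)}=\pi_{(j)}^{\,\ell}\,[\pi_{(j)},\pi_{(j)}].
$$
Their intersection is trivial, because surface groups are residually finite $\ell$-groups.
The monodromy on $X_j$ is induced by the restriction $\Aut(\pi)\to\Aut(\pi_{(j)})$, which
is defined on all of $\Aut(\pi)$. It maps $\Aut^+(\pi)$ into $\Aut^+(\pi_{(j)})$, and it maps
$\pi_{(j)}\subset\pi$ onto the point-pushing subgroup of $(Y_j,y_j)$. So (i) follows from
Proposition~\ref{prop:large}(b).

For (ii) let $\varphi\neq1$. Some commutator $\gamma$ of $\varphi$ with an element of $\pi$
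is a nontrivial element of $\pi$, and it acts trivially whenever $\varphi$ does. It is thus
enough to treat $\gamma$. Write $\gamma=\gamma_0^{\ell^vk}$, where $\gamma_0$ is not a
proper power and $\ell\nmid k$. Let $L$ be the axis of $\gamma_0$ in the hyperbolic plane.

The elements $g\in\pi$ such that $gL$ crosses $L$ form finitely many double cosets
$\langle\gamma_0\rangle g_i\langle\gamma_0\rangle$. No $g_i$ commutes with $\gamma_0$, so
$[g_i,\gamma_0]\notin\pi_{(j)}$ for large $j$. Then the normal subgroup $\pi_{(j)}$ misses all
these double cosets, and $L$ projects to a simple closed geodesic on $Y_j$.

On $Y_{j+1}$ and on all later surfaces this geodesic is nonseparating. Indeed, a lift of a
nonseparating curve is nonzero in homology. If the curve separates $Y_j$, then
$H_1(Y_j,\mathbb Z/\ell)=A\oplus A'$, with $A,A'\neq0$ coming from the two sides. The dual
graph of its preimage in $Y_{j+1}$ is the complete bipartite graph on $A$ and $A'$, and no
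edge disconnects this graph.

Let $\ell^{e_j}$ be the order of $\gamma_0$ modulo $\pi_{(j)}$; then $e_j\to\infty$. For large
$j$ the element $\alpha=\gamma_0^{\ell^{e_j}}$ is conjugate in $\pi_{(j)}$ to a nonseparating
simple loop, and $\gamma^{\ell^{e_j-v}}=\alpha^k$. By Proposition~\ref{prop:large}(a) this
power of $\gamma$ acts nontrivially on $X_j$, hence so does $\gamma$.
\end{proof}
\begin{remark}{\rm
In the language of~\cite{K}, the deformation $Z\to Y_j$ breaks the symmetry of the covering
$Y_j\to Y$: among the preimages of $y$ only $y_j$ is nonapparent. If $Z$ were branched at all
the preimages, a loop would push all of them at once. We would obtain only braids commuting
with the deck group, and the normality used in Proposition~\ref{prop:large} would be lost.}
\end{remark}

\section{Construction of Belyi Functions of Hyperbolic $D$-Type}
 \label{sec:belyi}
In this section $\langle m_0,m_1,m_\infty\rangle$ is hyperbolic and all prime divisors of
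$m_0m_1m_\infty$ belong to $P$. We need one regular dessin of this $D$-type with good
reduction outside $P$. It comes from the hypergeometric equation with exponent differences
$1/m_0$, $1/m_1$, $1/m_\infty$.
\begin{proposition}
 \label{prop:seed}
There is a connected finite \'etale Galois covering $Y^\circ\to U$ whose ramification indices
over $0,1,\infty$ are exactly $m_0,m_1,m_\infty$.
\end{proposition}
\begin{proof}
Put
$$
\mu_t=\frac12\left(1-\frac1{m_0}-\frac1{m_1}-\frac1{m_\infty}\right),\qquad
\mu_k=1-\frac1{m_k}-\mu_t\quad(k=0,1,\infty).
$$
These four numbers lie in $(0,1)$ and have sum $2$. Their least common denominator $N$
divides $2m_0m_1m_\infty$, so it is invertible in $R$. Therefore the equation
$$
w^N=x^{N\mu_0}(x-1)^{N\mu_1}(x-t)^{N\mu_t}
$$
defines, after normalization, a smooth projective family of curves over $U$. Its first
cohomology $H$, with coefficients in $\mathbb Q_2(\zeta_N)$, is a continuous representation
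of $\pi_1(U)$, since $2\in P$.

For each primitive character $\chi$ of the group of $N$-th roots of unity, the eigenspace
$H_\chi$ has dimension two. By Euler's integral it is a hypergeometric local system on the
complex $t$-line (see~\cite{DM}). The ratio of the eigenvalues of its local monodromy at $k$
is a Galois conjugate of $\exp2\pi i(1-\mu_k-\mu_t)=\exp(2\pi i/m_k)$.

The group $\pi_1(U)$ permutes these eigenspaces, so it acts on
$E=\bigoplus_\chi{\rm End}(H_\chi)$. The local monodromy at $k$ has order exactly $m_k$ on $E$.
The image of $\pi_1(U)$ in ${\rm GL}(E)$ is compact, hence has a torsion-free open normal
subgroup. The quotient by this subgroup defines the required covering.
\end{proof}
\begin{proposition}
 \label{prop:belyi}
There are Belyi functions over $\mathbb Q$ of $D$-type $\langle m_0,m_1,m_\infty\rangle$ and
of arbitrarily large degree $n$, with monodromy group $A_n$ and good reduction outside $P$.
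\end{proposition}
\begin{proof}
Let $\Delta$ be the Galois group of $Y^\circ\to U$, and let $\mathcal Y$ be the normalization
of $\mathbb P^1_R$ in $Y^\circ$. By Remark~\ref{rem:abh} it is smooth and projective over
$R$. Its ring of global functions $O$ is finite \'etale over $R$, and the fibres of
$\mathcal Y\to{\rm Spec}\,O$ are geometrically connected. A complex fibre $Y$ is a regular
dessin of the given $D$-type. By~(\ref{eq:RH}) its genus $h$ is at least $2$. Thus
$Y=\pi\backslash\mathbb H$, where $\pi$ is a torsion-free normal subgroup of finite index in
the Fuchsian triangle group $\Gamma$.

Consider the family $\mathcal Y\times_OY^\circ\to Y^\circ$, marked by the diagonal section.
The diagonal action of $\Delta$ preserves the section. So the family descends to a family of
pointed curves over $U=Y^\circ/\Delta$, and we get a morphism over $R$,
$$
\nu:U\longrightarrow\M_{h,1}.
$$
Over $\mathbb C$ this family is obtained as follows. Take $Y\times\mathbb H\to\mathbb H$, marked
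by the projection $\mathbb H\to Y$, remove the elliptic points from the base, and divide by
the diagonal action of $\Gamma$. Hence its monodromy is the composition
$$
\pi_1(U(\mathbb C))\longrightarrow\Gamma\longrightarrow\Aut^+(\pi),
$$
where $\Gamma$ acts on $\pi$ by conjugation. The second arrow is injective, since $\pi$ has
trivial centralizer in $\PSL_2(\mathbb R)$.

Now $\nu^*\mathcal H_j$ is a finite \'etale covering of $U$ of degree $n_j$. Its geometric
monodromy group is the image of $\Gamma$, and $\pi\subset\Gamma\subset\Aut^+(\pi)$. By
Theorem~\ref{thm:universal}(i) this group equals $A_{n_j}$ for large $j$. In particular the
covering is geometrically connected, so it defines a Belyi function over $\mathbb Q$ with good
reduction outside $P$. Finally, by Theorem~\ref{thm:universal}(ii), for large $j$ none of the
finitely many nontrivial powers of $x_0,x_1,x_\infty$ acts trivially. Thus the $D$-type is
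exactly $\langle m_0,m_1,m_\infty\rangle$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.
\begin{remark}{\rm
For the $D$-type $\langle4,4,4\rangle$, which suffices for the conjecture of Roberts, the
morphism $\nu$ can be written down directly. It is given by the pointed quartics
$$
t\,u^4+(1-t)\,v^4=w^4,\qquad y=(1:1:1),
$$
which are smooth over $U$. The fibre of the Belyi function over $t$ is the set $X(Y_j,y_j)$
attached to this quartic.}
\end{remark}
\begin{remark}{\rm
For the $D$-type $\langle2,3,7\rangle$ we may take $P=\{2,3,7\}$, because
$|\PSL_2(7)|=2^3\cdot3\cdot7$. The Galois closures of our functions attain the Hurwitz bound
$84(g-1)$. So, for infinitely many $n$, there is a Hurwitz curve with automorphism group
$A_n$ which is defined over a field of degree at most two and has good reduction outside
$2$, $3$ and $7$.}
\end{remark}

We finish with a digression into group theory. Here the set $P$ plays no role, and one may
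take $T=A_5$.
\begin{proposition}
 \label{prop:fuchsian}
Every cocompact Fuchsian group $\Gamma$, in particular the fundamental group of every closed
orientable surface of genus at least two, has characteristic subgroups $K_j$ with
$\Gamma/K_j\cong A_{n_j}$ and $n_j\to\infty$. Each nontrivial element of $\Gamma$ lies in only
finitely many $K_j$.
\end{proposition}
\begin{proof}
Choose a torsion-free characteristic subgroup $\pi\subset\Gamma$ of finite index. Restriction
gives a homomorphism $\Aut(\Gamma)\to\Aut(\pi)$, so $\Aut(\Gamma)$ acts on $X_j$. Let $K_j$ be
the kernel of the action of the inner automorphisms. It is normal in $\Aut(\Gamma)$, that is,
characteristic in $\Gamma$. Since $\pi\subset\Gamma\subset\Aut^+(\pi)$, both assertions follow
from Theorem~\ref{thm:universal}, after discarding finitely many $j$.
\end{proof}
\begin{proposition}
 \label{prop:mcg}
Let $S$ be a connected oriented surface of finite type with negative Euler characteristic.
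Let $\Mod(S,*)$ be the group of mapping classes which fix a point $*$ and may permute the
punctures. For each $\varphi\neq1$ in $\Mod(S,*)$ there are infinitely many $n$ and
epimorphisms $\Mod(S,*)\to A_n$ which do not kill $\varphi$ and are surjective on
$\pi_1(S,*)$.
\end{proposition}
\begin{proof}
The group $\Mod(S,*)$ acts faithfully on $\pi_1(S,*)$, so some commutator $\gamma$ of
$\varphi$ with an element of $\pi_1(S,*)$ is nontrivial. Choose a characteristic subgroup
$\Lambda\subset\pi_1(S,*)$ of finite index such that $\gamma\notin\Lambda$ and the loops around
the punctures have order at least $4$ modulo $\Lambda$. Fill in the punctures of the
corresponding covering. By the Riemann--Hurwitz formula the resulting pointed surface $(Y,y)$
has genus at least two.

Lifting of homeomorphisms gives a homomorphism $\Mod(S,*)\to\Aut^+(\pi)$, where
$\pi=\pi_1(Y,y)$. On $\pi_1(S,*)$ it factors through the conjugation action of the Fuchsian
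group $\Gamma\supset\pi$ of the orbifold $Y/(\pi_1(S,*)/\Lambda)$. Hence the image of
$\pi_1(S,*)$ contains $\pi$. The image of $\gamma$ is nontrivial, because $\gamma$ is nontrivial
in $\Gamma/\pi$. So the image of $\varphi$ is nontrivial too, and
Theorem~\ref{thm:universal} applies.
\end{proof}
\begin{remark}{\rm
For the sphere with $r\geq3$ punctures, $\Mod(S,*)$ is the braid group $B_r$ modulo its center.
This quotient is therefore residually alternating, and $B_r$ maps onto infinitely many
alternating groups. The fundamental group of an orientable hyperbolic $3$-manifold of finite
volume, fibred over the circle with fibre $S$, lies between $\pi_1(S,*)$ and $\Mod(S,*)$, so it
is residually alternating as well. The marked point is essential for our argument, which says
nothing about the mapping class groups of closed unmarked surfaces.}
\end{remark}

\end{document}
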